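\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem-non}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition-non}{Definition}
\newtheorem*{remark-non}{Remark}

\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}\def\Af{\mathbb{A}_f}
\def\Aut{\textnormal{Aut}}\def\Gal{\textnormal{Gal}}\def\Hom{\textnormal{Hom}}
\def\Res{\textnormal{Res}}\def\Tr{\textnormal{Tr}}\def\Sh{\textnormal{Sh}}
\def\ST{\textnormal{ST}}\def\NS{\textnormal{NS}}\def\HH{\textnormal{H}}
\def\SO{\textnormal{SO}}\def\OO{\textnormal{O}}\def\UU{\textnormal{U}}
\def\Dih{\textnormal{Dih}}\def\Dic{\textnormal{Dic}}
\def\dd{\mathfrak{d}}\def\cO{\mathcal{O}}
\def\la{\langle}\def\ra{\rangle}
\def\head#1{\par\medskip\noindent\textbf{#1.}\quad}

\begin{document}
\title[Sato--Tate groups of K3 surfaces]
{There are exactly 328 transcendental\\ Sato--Tate groups of K3 surfaces}
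\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J28; Secondary 11F80, 11G18}
\keywords{Sato--Tate group, K3 surfaces, component group, real multiplication}

\begin{abstract}
The Sato--Tate groups of abelian varieties over number fields have been
classified in dimension at most three. We solve the corresponding problem for
the transcendental cohomology of K3 surfaces: exactly $328$ groups occur.

The possible identity components were known. We determine the possible groups
of components, and we realise each of them by a K3 surface over a number field.
\end{abstract}

\maketitle

\section{Introduction}

In 2012, Fit\'e, Kedlaya, Rotger and Sutherland~\cite{FKRS} proved that abelian
surfaces over number fields have exactly $52$ different Sato--Tate groups.
For abelian threefolds the number is $410$, by work of Fit\'e, Kedlaya and
Sutherland~\cite{FKS}. The same question can be asked for the transcendental
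part of the cohomology of a K3 surface, which is the part on which the Galois
group acts with infinite image.

Here the identity component is known by theorems of Zarhin~\cite{Zar},
Tankeev~\cite{Tan} and Andr\'e~\cite{And1}. The group of components was studied
by Elsenhans and Jahnel. They bound it from above by a
normaliser~\cite{EJ1}, and from below in terms of the endomorphism
field~\cite{EJ2}; the lower bound is sharp if that field is a CM field.
These results leave open which groups occur.

\head{Main result}
We give the complete list, which consists of $328$ groups. They are singled out
by a freeness condition on the group of components, with two exceptions that
come from Hilbert reciprocity.

Most of the work lies in the construction of surfaces. We use the transitivity
of a Galois action on a Shimura variety to reduce it to a question about
$p$-adic lattices. Our treatment of invariant lattices through their
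discriminant forms follows Bayer-Fluckiger and Taelman~\cite{BT}.

Section~2 fixes notation and describes the Sato--Tate group of a given surface.
Section~3 states and proves the classification. Section~4 lists some
consequences and relates them to known existence results.

\section{Preliminaries}

All K3 surfaces are projective. We write $\la a\ra$ for the form of rank one
with Gram matrix~$(a)$. A lattice is \emph{unimodular} if it equals its dual;
it need not be even. The groups $C_n$, $\Dih_n$ and $\Dic_n$ are cyclic,
dihedral and dicyclic, of order $n$, $2n$ and~$4n$.

\head{The transcendental space}
Let $X$ be a K3 surface over a finitely generated field $k\subset\CC$. Let
$T\subset\HH^2(X(\CC),\QQ(1))$ be the orthogonal complement of $\NS(X_\CC)$.
It has signature $(2,r-2)$, with $r\le21$. By~\cite{Zar}, the algebra $E$ of
Hodge endomorphisms of~$T$ is a totally real field (the \emph{real case}) or a
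CM field (the \emph{CM case}). It acts on $\HH^{2,0}$ through an embedding
$\sigma\colon E\to\CC$. Let $F$ be the maximal totally real subfield of~$E$,
and put $e=[F:\QQ]$ and $m=\dim_ET$.

The intersection form is $\Tr_{E/\QQ}\circ\varphi$ for a unique $E$-valued
form~$\varphi$, symmetric in the real case and hermitian in the CM case. It is
negative definite at the real places of~$F$ other than~$\sigma$. The Hodge
group of~$T$ is
\[
 H=\Res_{F/\QQ}\SO(\varphi)\qquad\text{or}\qquad H=\Res_{F/\QQ}\UU(\varphi),
\]
respectively~\cite{Zar}. In the real case $m\ge3$, see lemma~3.2 of~\cite{vG}.

The motive of~$X$ is abelian, and all Hodge classes on powers of~$X$ are
absolute Hodge (th\'eor\`emes 0.6.2 and~7.1 of~\cite{And2}). Thus for
$\tau\in\Aut(\CC)$ the isomorphism
$\tau_*\colon\HH^2(X_\CC,\Af(1))\to\HH^2(\tau X_\CC,\Af(1))$ maps rational
Hodge tensors to rational Hodge tensors, compatibly with the action of~$\tau$
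on de~Rham cohomology.

\head{The group $A$}
In the CM case, put $A=\Aut(E)$, let $c\in A$ be complex conjugation, and put
$\Omega=\Hom(E,\CC)$.

In the real case, let $D=\bigwedge_E^mT$. This is a quadratic line
$\la\delta\ra$ over~$E$, with $\delta=\det\varphi$. Let $A$ be the group of
semilinear isometries of~$D$, that is, of bijections~$g$ that are semilinear for
an automorphism of~$E$, again written~$g$, and satisfy
$\varphi(gx,gy)=g\varphi(x,y)$. Put $c=-1\in A$. Let $\Omega$ be the set of
pairs $(\iota,v)$, where $\iota\colon E\to\CC$ and
$v\in D\otimes_\iota\CC$ has norm~$1$. The group~$A$ does not change if $\delta$
is multiplied by a rational number. If $E/\QQ$ is Galois and $\delta\in\QQ$,
then $A=\Gal(E/\QQ)\times\la c\ra$. If $E$ and its quadratic extension
$E(\sqrt\delta)$ are Galois over~$\QQ$, then $A=\Gal(E(\sqrt\delta)/\QQ)$.

In both cases $\Omega$ has $2e$ elements, $c$ is central, and $A$ acts
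\emph{freely} on~$\Omega$. Indeed, an element with a fixed point acts trivially
on~$E$, and $c$ has no fixed point.

A \emph{lift} of $g\in A$ at a prime~$p$ is a $g$-semilinear isometry of
$T_p=T\otimes\QQ_p$ which, in the real case, induces~$g$ on $D\otimes\QQ_p$. An
arbitrary $g$-semilinear isometry induces~$g$ up to one sign for each prime
of~$F$ above~$p$. These signs can be corrected by reflections.

\head{The Sato--Tate group}
Let $G_\ell\subset\OO(T_\ell)$ be the Zariski closure of the image of
$\Gal(\bar k/k)$. The \emph{transcendental Sato--Tate group}
$\ST(X)\subset\OO(r)$ is a maximal compact subgroup of $G_\ell(\CC)$, for some
embedding $\QQ_\ell\to\CC$. We consider it up to conjugacy in~$\OO(r)$.

By \cite{Tan,And1} we have $G_\ell^\circ=H_{\QQ_\ell}$. It follows from the main
theorem of Cantoral-Farf\'an and Commelin~\cite{CFC} that $G_\ell$ comes from
the motivic Galois group, so that its components are detected by Artin motives.
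In our situation these can be made explicit. Since $E$ and $D$ consist of
absolute Hodge classes, the Galois action on them defines a homomorphism
$\Gal(\bar k/k)\to A$ that is independent of~$\ell$. Call its image~$\Delta$.
The subgroup of $\OO(T)$ that acts trivially on~$E$, and on~$D$ in the real
case, is~$H$. Hence $\pi_0G_\ell=\Delta$. Note that every element of~$\Delta$
has a lift at every prime.

The identity component of $\ST(X)$ is
\[
 K=\SO(m)^e\subset\OO(em)\qquad\text{or}\qquad K=\UU(m)^e\subset\OO(2em).
\]
The normaliser of~$K$ permutes the $e$ irreducible summands, so it equals
$\OO(m)\wr S_e$ or $(\UU(m)\rtimes C_2)\wr S_e$. Its quotient by~$K$ is the
group $B_e=C_2\wr S_e$ of all permutations of~$\Omega$ that commute with~$c$.
For $\Delta\subset B_e$, write $K.\Delta$ for the inverse image of~$\Delta$ in
the normaliser. We have shown that
\begin{equation}\label{eq:st}
 \ST(X)=K.\Delta,\qquad \Delta\subset A\subset B_e .
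\end{equation}

\head{Moduli}
Let $\Lambda$ be an even unimodular lattice of signature $(3,19)$, and let
$h\in\Lambda$ be primitive with $h^2>0$. Put $V=h^\perp\otimes\QQ$, and let
$\SO(V)$ act trivially on~$h$. Let $S$ be the Shimura variety of $\SO(V)$ at
infinite level, with its canonical model over~$\QQ$.

Consider pairs $(Y,\eta)$, where $Y$ is a complex K3 surface and
$\eta\colon\Lambda\otimes\hat\ZZ\to\HH^2(Y,\hat\ZZ(1))$ is an isometry such that
$\eta(h)$ is an ample class. We require that there is an isometry
$f\colon\HH^2(Y,\QQ(1))\to\Lambda_\QQ$ with $f\eta\in\SO(V)(\Af)$. The
\emph{period point} $[f(\HH^{2,0}),f\eta]\in S(\CC)$ determines the pair up to
isomorphism, by the Torelli theorem~\cite{Huy}. Its formation commutes with
$\Aut(\CC)$, by a theorem of Rizov~\cite{Riz}; see also~\cite{MP}.

Now let $(T,\varphi)$ and $H$ be as above. The Shimura variety $\Sh(H)$ has
reflex field~$\sigma E$. We will use that
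\begin{equation}\label{eq:irr}
 \Sh(H)\ \text{is irreducible over $\sigma E$, at every level.}
\end{equation}
This follows from the reciprocity law of \cite[2.6.3]{Del}. In the real case the
spinor norm makes the set of geometric components a torsor under a quotient of
the finite id\`eles of~$E$, and an id\`ele~$t$ acts by~$t^{\pm1}$. In the CM case
the determinant makes it a torsor under a quotient of the finite id\`eles of
norm~$1$ over~$F$, and $t$ acts by $(t/\bar t)^{\pm1}$. Both actions are
transitive, the second by Hilbert~90.

\head{Two facts about lattices}

\smallskip\noindent
(L1) \emph{If the determinant of a quadratic space over~$\QQ_2$ has even
valuation, then every pro-$2$ group of isometries preserves a unimodular
lattice.}

Let $L$ be a maximal stable integral lattice. If $L^\vee/L$ had exponent~$2^j$
with $j\ge2$, then $L+2^{j-1}L^\vee$ would be integral. So $L^\vee/L$ is an
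$\FF_2$-vector space, of even dimension. Its isotropic vectors form a subspace
of codimension at most~$1$. If $L^\vee\ne L$, this subspace contains a nonzero
fixed vector, which contradicts maximality.

\smallskip\noindent
(L2) \emph{Let $M$ be an odd unimodular lattice of signature $(3,19)$. Its even
sublattice~$M_0$ lies in exactly two even unimodular lattices~$\Lambda_\pm$. The
reflection in a vector $w\in M$ with $w^2=-1$ exchanges them.}

A characteristic vector $\chi$ of~$M$ satisfies $\chi^2\equiv0\bmod 8$. The two
lattices are $M_0+\ZZ\chi/2$ and $M_0+\ZZ(\chi/2+w)$, and the reflection maps
$\chi/2$ to $\chi/2+(\chi\cdot w)w$, where $\chi\cdot w$ is odd. Note that
$\Lambda_\pm$ agree with~$M$ at odd primes, and that every isometry of
$M\otimes\ZZ_2$ permutes their completions at~$2$.

\section{Main result}

\begin{definition-non}
A subgroup $\Delta\subset B_e$ is \emph{admissible} if the group
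$\la\Delta,c\ra$ acts freely on~$\Omega$ and is not isomorphic to~$C_2^4$.
\end{definition-non}

\begin{theorem-non}
A closed subgroup of $\OO(r)$ is the transcendental Sato--Tate group of a K3
surface over a number field if and only if it is conjugate to $K.\Delta$, where
$\Delta\subset B_e$ is admissible and one of the following holds:
\begin{enumerate}
 \item[(i)] $K=\SO(m)^e$, with $m\ge3$ and $r=em\le21$;
 \item[(ii)] $K=\UU(m)^e$, with $m\ge1$ and $r=2em\le20$.
\end{enumerate}
There are $162$ conjugacy classes of the first kind and $166$ of the second.
\end{theorem-non}

\noindent\emph{Proof.}
We first show that the conditions are necessary. Then we give a criterion for
the existence of a surface, and verify it in all cases. The count comes last.

\head{Step 1: necessity}
In view of~\eqref{eq:st}, we only have to exclude $\la\Delta,c\ra\cong C_2^4$.
In that case $8$ divides~$e$. So we are in the CM case, with $e=8$, $m=1$ and
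$\Gal(E/\QQ)=\la\Delta,c\ra$. Write $\varphi=\la a\ra$. The element $a\in F$ is
negative at exactly seven real places. By Hilbert reciprocity, the set of finite
primes of~$F$ at which $a$ is not a norm from~$E$ has odd cardinality. This set
is stable under~$\Delta$, because the elements of~$\Delta$ have lifts at all
primes. Hence it contains a prime fixed by~$\Delta$. This prime does not split
in~$E$, so its decomposition group is~$C_2^4$. But
$\QQ_p^\times/\QQ_p^{\times2}$ has order at most~$8$, a contradiction.

\medskip
For the converse, note that extending the base field replaces~$\Delta$ by an
arbitrary subgroup. If $\Delta$ is admissible, then $\la\Delta,c\ra$ lies in a
group $A\not\cong C_2^4$ of order~$2e$ in which $c$ is central. One can take the
product with a cyclic group, except that for $e=8$ one embeds $C_2^3$ in
$C_4\times C_2^2$. A free action is determined by its number of orbits. It is
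therefore enough to realise $K.A$ for each such pair $(A,c)$, acting regularly
on~$\Omega$.

\head{Step 2: a criterion}
Let $(T,\varphi)$ be an abstract quadratic or hermitian space over a field~$E$,
with signatures as in \S2 and with $m\ge3$ in the real case. Suppose that its
group~$A$ has order~$2e$. We claim that $K.A$ is realised if the following
holds.
\begin{quote}
$(*)$ There are a rational quadratic space~$N$, a vector $h\in N$ with $h^2>0$,
and an even unimodular lattice $\Lambda\subset T\oplus N$ of signature $(3,19)$
with this property. For every $g\in A$ there are an isometry~$\rho$ of~$N$
fixing~$h$, and lifts $u_p$ of~$g$ at all primes~$p$, such that
$u_p\oplus\rho$ preserves $\Lambda\otimes\ZZ_p$.
\end{quote}

Choose a period~$x$ such that $[x,1]\in\Sh(H)(\CC)$ is generic
over~$\bar\QQ$. The Hodge group of~$x$ is then normal in~$H$. It equals~$H$,
since $H_\CC$ is normally generated by the Galois conjugates of the Hodge
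cocharacter. By the surjectivity of the period map~\cite{Huy} there is a complex
K3 surface~$X$ with $\HH^2(X,\ZZ(1))=\Lambda$ and period~$x$. It has
transcendental space~$T$, endomorphism field~$E$, and $\NS(X)=\Lambda\cap N$.

The isometries~$\rho$ preserve $\NS(X)$ and fix~$h$, so they generate a finite
group that preserves the positive cone. The group of isometries of $\NS(X)$ that
preserve this cone is the semidirect product of the Weyl group and the
stabiliser of the ample cone. The Weyl group preserves~$\Lambda$ and acts
trivially on~$T$. We may thus replace each~$\rho$ by its projection to the
stabiliser. The projections generate a finite group, which fixes an ample class.
So we may assume that $h$ is primitive and ample.

Fix $g\in A$, and put $u=(u_p\oplus\rho)_p$. Choose $\tau\in\Aut(\CC)$ with
$\tau\sigma=\sigma g$, and put
\[
 Y=\tau X,\qquad \eta=\tau_*\circ u^{-1}.
\]
For $a\in E$, the map $\eta a\eta^{-1}=\tau_*\,g^{-1}(a)\,\tau_*^{-1}$ is a
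rational Hodge endomorphism of the transcendental space $T(Y)$. It acts on
$\HH^{2,0}(Y)$ by $\tau\sigma g^{-1}(a)=\sigma(a)$. For this $E$-structure
$T(Y)$ has the same signatures as~$T$, and $\eta$ identifies their completions
at all finite primes. By the theorems of Hasse--Minkowski and Landherr there is
an $E$-linear isometry $f_T\colon T(Y)\to T$. In the real case $\eta$ induces
the rational map $\tau_*g^{-1}$ on~$D$. Hence $\det_E(f_T\eta)=\pm1\in E$, and
we make it~$1$ by composing $f_T$ with a reflection.

The restriction of~$\eta$ to~$N$ is rational; let $f_N$ be its inverse. For
$f=f_T\oplus f_N$ we obtain $f\eta\in H(\Af)$. So the period point of $(Y,\eta)$
is the image of a point $y\in\Sh(H)(\CC)$. This point is generic over~$\bar\QQ$,
because the moduli points of $X$ and~$\tau X$ have the same transcendence
degree. By~\eqref{eq:irr}, the points $y$ and $[x,1]$ are two complex embeddings
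of one countable field. Hence some $\tau'\in\Aut(\CC/\sigma E)$ maps $y$ to
$[x,1]$, and then $\tau'(Y,\eta)\cong(X,\mathrm{id})$. In other words,
$\vartheta=\tau'\tau$ admits a polarised isomorphism
$\iota\colon X\to\vartheta X$ with $\iota^*\vartheta_*=u$.

We now choose a field of definition. The pair $(X,h)$ has a model over the
algebraic closure~$k_0$ of its field of moduli. The field $k_0$ is stable
under~$\vartheta$, and $\iota$ is defined over it. The projective embeddings
of~$X$ by the complete system~$|3h|$ form a torsor under a projective linear
group, hence an irreducible $k_0$-variety. Fix a complex point~$j$ of it that is
generic over~$k_0$. Then $\vartheta(j)\circ\iota$ is generic as well. After
composing~$\vartheta$ with an element of $\Aut(\CC/k_0)$, which does not change
$\iota^*\vartheta_*$, we have $\vartheta(j)\circ\iota=j$.

Thus $\vartheta$ fixes the field~$k$ generated by the Hilbert point of~$j(X)$,
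and it acts on the cohomology of the $k$-surface $j(X)$ by~$u$. The field~$k$ is
finitely generated and does not depend on~$g$. So this surface has $\Delta=A$.

Finally, spread the surface out over a $\QQ$-variety with function field~$k$.
By Hilbert irreducibility for $\ell$-adic Lie groups \cite[\S10.6]{Ser}, some
closed fibre has the same Galois image on $\ell$-adic cohomology. This image
determines~$T_\ell$, as the orthogonal complement of the vectors with finite
orbit. That fibre therefore has Sato--Tate group~$K.A$, which proves the claim.

\head{Step 3: the odd primes}
In this step and the next we fix $E$ and~$m$. In the real case we also fix
$\delta=(-1)^m\delta_0$, with $\delta_0$ totally positive. We assume that
$|A|=2e$, and we construct~$T$ from its completions. Duality of lattices refers
to the trace form. Let $\dd$ be the different of~$E$.

Call an odd prime~$p$ \emph{bad} if for one, and hence every, prime
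$\lambda\mid p$ of~$F$:
\begin{itemize}
 \item in the real case, $v_\lambda(\delta)+m\,v_\lambda(\dd)$ is odd;
 \item in the CM case, $m$ is odd and $\lambda$ ramifies in $E/F$.
\end{itemize}
By Hilbert's formula for the different, $\dd$ has odd valuation above~$p$ if and
only if the inertia groups at~$p$ have even order. Put $\cO=\cO_E\otimes\ZZ_p$.

\smallskip
\emph{If $p$ is not bad, there is a space $T_p$ with a unimodular lattice~$L_p$
that is preserved by a lift of every $g\in A$.}

In the CM case with $E/F$ unramified above~$p$, take $\la x\ra^m$, where
$x\in F\otimes\QQ_p$ generates~$\dd^{-1}$. Lifts exist because the unit $g(x)/x$
is the norm of a unit. In the remaining CM case $m$ is even, and we take the
hyperbolic lattice $(\cO\oplus\dd^{-1})^{m/2}$, with $A$ acting on coordinates.
In the real case take $\la x,\dots,x,x'\ra$ of determinant~$\delta$, where $x$
and~$x'$ generate~$\dd^{-1}$. Such a lattice is determined by its rank and
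determinant \cite[92:1]{OM}. So it is isometric to its conjugate by~$g$, and
reflections in a basis vector correct the signs.

\smallskip
Now let $p$ be bad. Let $R$ be the product of the residue fields of~$F$
above~$p$, and put $n=\dim_{\FF_p}R$. Let $a\in R^\times$ be such that $g(a)/a$
is a square for all $g\in A$. Write $R_a$ for $R$ with the form
$\Tr_{R/\FF_p}(axy)$.

\smallskip
\emph{There is a space $T_p$ with an integral lattice~$L_p$ of discriminant form
$\frac1pR_a$, such that every $g$-semilinear isometry of~$R_a$ is induced by a
lift of~$g$ that preserves~$L_p$.}

Let $\mathfrak r$ be the radical of~$\cO$, and let $x\in F\otimes\QQ_p$ generate
$\mathfrak r\dd^{-1}$. In the CM case this is possible because $\dd$ has odd
valuation. The lattice $\la x\ra$ has discriminant group
$\mathfrak r^{-1}/\cO\cong R$, and after scaling~$x$ by a unit its discriminant
form is $\frac1pR_a$. Put $L_p=\la x\ra\oplus L'$, where $L'$ is a unimodular
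lattice of rank $m-1$ as above. It is hyperbolic in the CM case, and has
determinant $\delta/x$ in the real case. A $g$-semilinear isometry of
$\mathfrak r^{-1}/\cO$ has the form $y\mapsto t\,g(y)$ with $t^2\equiv g(x)/x$.
It lifts to $\la x\ra$ by Hensel's lemma. We extend it to~$L'$ as before, and
correct the signs there.

\smallskip
A stable Lagrangian subspace of a discriminant form gives a stable unimodular
overlattice. We produce one for three types of bad primes.

\smallskip\noindent
\emph{Type I: $p$ is totally ramified in~$F$.}
Then $R=\FF_p$. Take $a=-1$ and lifts that act trivially on~$R$. The diagonal is
a stable Lagrangian for $L_p\oplus\la p\ra$.

\smallskip\noindent
\emph{Type II: $A$ is a $2$-group, $p\equiv3\bmod8$, and $n\le4$.}
Take $a=1$ and the natural action of~$A$ on~$R$, which factors through a
subgroup of~$\Dih_4$. Since $p\equiv3\bmod4$, every irreducible
$\FF_p$-representation of such a group is the reduction of a signed permutation
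representation on $\ZZ$ or~$\ZZ^2$. Its invariant symmetric forms are the
multiples of the standard one. Since $2$ is not a square modulo~$p$, it follows
that $R_1$ is the reduction of an $A$-lattice $\bigoplus_i\la b_i\ra^{d_i}$ with
$b_i\in\{1,2\}$. Put $N_1=\bigoplus_i\la-pb_i\ra^{d_i}$. This $A$-lattice is
negative definite of rank~$n$, and unimodular away from~$2p$. The diagonal is a
stable Lagrangian for $L_p\oplus(N_1\otimes\ZZ_p)$.

\smallskip\noindent
\emph{Type III: $A$ is a $2$-group, $p=5$, and $R$ is $\FF_{25}$ or $\FF_5^4$.}
We find an isometry~$J$ of~$R_a$ with $J^2=-1$ that commutes with a
$g$-semilinear isometry for every~$g$. An eigenspace of~$J$ is then a stable
Lagrangian for $L_p$ itself. If $R=\FF_{25}$, take a nonsquare~$a$ and
$J(y)=a^2y^5$; the semilinear isometries are $1$ and~$J$. If $R=\FF_5^4$, take
$a=1$. The group~$A$ preserves a partition of the coordinates into two pairs.
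Let $J$ act on each pair by $(y,z)\mapsto(-z,y)$. Every permutation that
preserves the partition lifts to a signed permutation commuting with~$J$.

\head{Step 4: the prime $2$}
Assume that $r\le20$, and that
\begin{quote}
$(\dagger)$ the stabiliser $P\subset A$ of a prime $\lambda\mid2$ of~$F$ is a
Sylow $2$-subgroup, and in the CM case $\lambda$ does not split in~$E$.
\end{quote}
There are two isometry classes of spaces $T_\lambda$ of rank~$m$
over~$E_\lambda$, with determinant~$\delta$ in the real case. They are
distinguished by a sign, namely the Hasse invariant or the norm class of the
determinant. So each of them is fixed by~$P$. We choose one and transport it to
the other primes above~$2$ by means of~$A$.

The number of these primes is odd. Hence exactly one of the two choices
satisfies the product formula, together with the required signatures and the
spaces of step~3. We obtain a global space~$T$ with these completions
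(\cite[72:1]{OM} and \cite[Ch.~10]{Sch}). We arrange that almost all~$L_p$ are
completions of one lattice in~$T$.

There is a pro-$2$ group of lifts to~$T_\lambda$ that maps onto~$P$. Indeed,
write $T_\lambda$ as the sum of an anisotropic space and hyperbolic planes. By
Witt cancellation the anisotropic part has $g$-semilinear isometries for all
$g\in P$, and together they form a compact group. Let $g$ act on the coordinates
of the hyperbolic planes. In the real case, correct the sign by a reflection of
the anisotropic part or, if that part is zero, by exchanging the two coordinates
of one plane. This gives a compact group of lifts that maps onto~$P$, and we take
a Sylow pro-$2$ subgroup.

Let $\varepsilon\in\ZZ/2$ be the valuation of the determinant of the trace form
on~$T_\lambda$. For both isometry classes,
\[
 \varepsilon=m\,v_2(\operatorname{disc}E_\lambda)
   +v_2(\mathrm N_{E_\lambda/\QQ_2}\delta),
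\]
where the last term is omitted in the CM case. We claim that $(*)$ holds in each
of the following situations.
\begin{enumerate}
 \item[(a)] $P=A$, and all bad primes are of type~III, except for at most one
  of type~II with $n\le20-r$.
 \item[(b)] $\varepsilon=0$, and there is at most one bad prime, which is of
  type~I.
 \item[(c)] $\varepsilon=1$, there is no bad prime, and $[A:P]\le20-r$.
\end{enumerate}

Define an $A$-lattice $N'=\la b\ra\oplus N_1\oplus\la-1\ra^j$ of signature
$(1,20-r)$, with trivial action outside~$N_1$, as follows. In~(a), let $N_1$ be
the lattice attached to the prime of type~II, or zero if there is none. Choose
$b\in\{1,2\}$ such that the determinant of $T\oplus N'_\QQ$ has even valuation
at~$2$. In~(b), let $N_1=0$, and let $b$ be the bad prime, or~$1$ if there is
none. In~(c), let $b=1$, and let $N_1$ be a sum of copies of $\la-2\ra$ indexed
by the primes of~$F$ above~$2$ and permuted by~$A$.

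For every~$p$, the space $T_p\oplus(N'\otimes\QQ_p)$ now contains a unimodular
lattice that is preserved, for each $g\in A$, by $u_p\oplus g$ for some
lift~$u_p$. For odd~$p$ this is step~3. For $p=2$ in situation~(a) it is~(L1).
In (b) and~(c), apply (L1) to $T_\lambda$ and to $T_\lambda\oplus\la-2\ra$,
respectively. Then transport the resulting lattice to the other primes above~$2$
by lifts of coset representatives for $A/P$. Every $g\in A$ permutes these
blocks up to elements of~$P$, and the rest of~$N'$ is unimodular at~$2$.

These local lattices define a unimodular lattice~$M'$ of signature $(3,18)$. Put
$M=M'\oplus\ZZ w$ with $w^2=-1$, and let $\Lambda=\Lambda_+$ as in~(L2). For
$g\in A$, let $\rho$ act by~$g$ on~$N'$ and by a sign on~$w$. By~(L2), one of
the two signs makes $u_2\oplus\rho$ preserve $\Lambda\otimes\ZZ_2$. At odd
primes both signs are allowed. With $h$ a generator of~$\la b\ra$, this
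proves~$(*)$.

\head{Step 5: fields for the $2$-groups}
It remains to find a suitable field for each pair $(A,c)$. Let $A$ be a
$2$-group. A subgroup of a $2$-group that surjects onto the Frattini quotient is
the whole group. So $(\dagger)$ holds if no quadratic subfield of~$E$ splits
at~$2$. In all cases below this follows from the fact that $-1,2,5$ is a basis
of $\QQ_2^\times/\QQ_2^{\times2}$, in which $3=11=-5$ and $7=31=-1$. Put
\[
 \alpha=2+\sqrt2,\qquad\beta=(5+\sqrt5)/2,\qquad\gamma=3+\sqrt3 .
\]
There are nine pairs $(A,c)$ of order at most~$8$. For these we use the
following table, with $E=F$ in the real case and $E=F(\sqrt{-\delta_0})$ in the
CM case.
\[
\begin{array}{l|l|l}
 F&\delta_0&A\\ \hline
 \QQ&1&C_2\\
 \QQ(\sqrt2)&1,\ \alpha&C_2^2,\ C_4\\
 \QQ(\sqrt\alpha)&1,\ 2+\sqrt\alpha&C_4\times C_2\ (c\text{ not a square}),\ C_8\\
 \QQ(\sqrt2,\sqrt3)&1,\ \alpha,\ \gamma,\ \alpha\gamma&
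   C_2^3,\ C_4\times C_2\ (c\text{ a square}),\ \Dih_4,\ Q_8
\end{array}
\]
Only $3$ can be bad, and only in the last row, where it has type~II with $n=2$.
So (a) applies, except in the real case with $(e,m)=(1,21)$ or $(4,5)$. We treat
the former in step~7. For $(4,5)$, the prime~$3$ is not bad if $\delta_0$ is
$\gamma$ or~$\alpha\gamma$, because $\delta$ and~$\dd$ both have valuation~$1$
there. If $\delta_0$ is $1$ or~$\alpha$, we use $F=\QQ(\sqrt2,\sqrt5)$ instead.
Then the only bad prime is~$5$, of type~III.

Order $16$ arises only in the CM case with $m=1$, where $20-r=4$. An odd prime
is then bad exactly when its inertia groups contain~$c$. The $14$ groups of
order~$16$ give $21$ pairs $(A,c)$. Up to automorphisms, there are three central
involutions in $C_4\rtimes C_4$. There are two in each of $C_8\times C_2$,
$C_4\times C_2^2$, $\Dih_4\times C_2$, $Q_8\times C_2$ and $C_2^2\rtimes C_4$,
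and one in each of the other groups. We must realise the $20$ pairs other
than~$C_2^4$. Sixteen of them come from explicit fields.
\begin{enumerate}
 \item Adjoin $\sqrt5$ to the five octic CM fields above whose group is
  not~$C_2^3$. This gives five pairs.
 \item Adjoin $i$ to the three real octic fields $F(\sqrt{\delta_0})$ with group
  $C_8$, $\Dih_4$ and~$Q_8$. This gives three pairs.
 \item For $C_{16}$ take the cyclic CM field of degree~$16$ and conductor~$64$.
  For $C_4\times C_4$ take $\QQ(\sqrt{-\alpha},\sqrt\beta)$.
 \item For $C_4\rtimes C_4$ take $\QQ(\sqrt{\pm\alpha},\sqrt{\pm\gamma})$. The
  three choices of signs other than $(+,+)$ give the three pairs.
 \item For $C_2^2\rtimes C_4$ take
  $\QQ\bigl(\sqrt{\pm\alpha},\sqrt7,\sqrt{\pm(3+\sqrt2)}\bigr)$ in the same way.
  This gives both pairs.
 \item For the central product $C_4\circ\Dih_4$ take
  $\QQ\bigl(\sqrt2,\sqrt5,\sqrt{11},\sqrt{-\alpha(4+\sqrt5)}\bigr)$.
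\end{enumerate}
In these fields only $3$ can be bad. If it is, then its inertia group has
order~$4$, so it has type~II with $n=4$. Hence (a) applies.

The four remaining groups are $\Dih_8$, the quaternion group $Q_{16}$, and the
groups $M_{16}$ and $SD_{16}$. The last two are $\la s,t\mid s^8=t^2=1\ra$ with
the further relation $tst=s^5$ and $tst=s^3$, respectively. We start from a
totally real field~$F$ with group $A/\la c\ra$:
\[
\begin{array}{l|l|l}
 A&F&\text{odd ramified primes}\\ \hline
 M_{16}&\QQ(\sqrt2,\sqrt\beta)&5\\
 SD_{16}&\QQ(\sqrt2,\sqrt\gamma)&3\\
 \Dih_8&\QQ\bigl(\sqrt{31},\sqrt{7+3\sqrt2}\bigr)&31\\
 Q_{16}&\QQ\bigl(\sqrt{11},\sqrt{4+\sqrt5}\bigr)&5,\ 11
\end{array}
\]
The obstruction to embedding $F$ in a field with group~$A$ lies in
$\mathrm{Br}(\QQ)[2]$. It vanishes at infinity and at the unramified primes. By
reciprocity we may ignore the prime~$2$. So it is enough to check the listed
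primes, where ramification is tame. A quadratic twist then makes the
solution~$E$ totally imaginary and unramified at all other odd primes.

For $M_{16}$ and $SD_{16}$, the inertia group in $A/\la c\ra$ is generated by
the image of~$s$, and Frobenius lies outside it. The tame relation at~$p$ lifts,
because $tst=s^p$. The bad primes are $5$, of type~III, and~$3$, of type~II,
respectively.

For $\Dih_8$, the two conjugates of $7+3\sqrt2$ reduce to $0$ and~$14$
modulo~$31$, and $14$ is a square. So the decomposition group is generated by a
reflection. Its lifts are involutions different from~$c$. There is thus no
obstruction and no bad prime.

For $Q_{16}$, both $11$ and $4+\sqrt5$ are squares in $\QQ_5(\sqrt5)$. So the
decomposition group at~$5$ is generated by a reflection. Its inverse image
is~$C_4$, and $\QQ_5(\sqrt5)$ lies in a cyclic quartic extension. Modulo~$11$
the conjugates of $4+\sqrt5$ reduce to $0$ and~$8$, and $8$ is not a square. So
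the decomposition group at~$11$ is~$C_2^2$. Its inverse image is~$Q_8$, in which
the tame relation holds because $11\equiv3\bmod4$. The prime~$5$ has type~III,
and $11$ has type~II with $n=4$.

In all four cases (a) applies.

\head{Step 6: fields for the other groups}
We use the Grunwald--Wang theorem, which allows us to prescribe finitely many
local components of a character of odd order.

If $e\in\{3,5,7,9\}$, then $A=A_0\times\la c\ra$ with $A_0$ abelian. Take a
field~$F$ with group~$A_0$ in which $2$ splits completely. Put $\delta_0=1$ in
the real case and $E=F(i)$ in the CM case. There is no bad prime and
$\varepsilon=0$, so (b) applies if $r\le20$.

Let $e=2q$ with $q\in\{3,5\}$. Then $A$ is one of $C_{2q}\times C_2$,
$\Dih_q\times C_2$, $C_{4q}$ and~$\Dic_q$. For $d\in\{2,q\}$ there is a cyclic
extension $F_d/\QQ(\sqrt d)$ of degree~$q$ with these properties: it is cyclic
or dihedral over~$\QQ$, as we please; the prime of $\QQ(\sqrt d)$ above~$2$
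splits completely in it; and if $d=q$, then $q$ is totally ramified.

In the cyclic case this is clear. In the dihedral case use a nontrivial
character $\psi/\psi'$, where $\psi$ has order~$q$ and is trivial above~$2$, and
$\psi'$ is its conjugate. If $d=q$, prescribe above~$q$ a character that is
nontrivial on $1+\sqrt q$ and trivial on $\sqrt q$ and $1+q\ZZ_q[\sqrt q]$. This
local character is ramified, and conjugation inverts it.

The fields $F_d$ are totally real. We take $F=F_d$ and conclude by the following
table. In every row $(\dagger)$ holds, and $E_\lambda$ is as indicated.
\[
\begin{array}{l|l|l|l|c|c|c}
 \text{case}&A&\text{choice}&E_\lambda&\varepsilon&\text{bad}&\text{apply}\\ \hline
 \text{real}&C_6\times C_2,\ \Dih_3\times C_2&F_3,\ \delta_0=1&
   \QQ_2(\sqrt3)&0&3&\text{(b)}\\
 \text{real}&C_{12},\ \Dic_3&F_2,\ \delta_0=\alpha&\QQ_2(\sqrt2)&0&-&\text{(b)}\\
 \text{CM}&C_{2q}\times C_2,\ \Dih_q\times C_2&E=F_2(i)&
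   \QQ_2(\zeta_8)&0&-&\text{(b)}\\
 \text{CM}&C_{12},\ \Dic_3&E=F_2(\sqrt{-\alpha})&
   \QQ_2(\sqrt{-\alpha})&1&-&\text{(c)}\\
 \text{CM}&C_{20},\ \Dic_5&E=F_5(\zeta_5)&\QQ_2(\zeta_5)&0&5&\text{(b)}
\end{array}
\]
Here $m=3$ in the real case and $m=1$ in the CM case. The discriminants of the
five fields $E_\lambda$ have valuations $2$, $3$, $8$, $11$ and~$0$.

\head{Step 7: rank $21$}
We are left with the real case and $(e,m)=(1,21)$, $(3,7)$ or $(7,3)$. Let $F$
be cyclic of degree~$e$. Since $e$ is odd, $\dd^{-1}=\mathfrak a^2$ for a
Galois-stable ideal~$\mathfrak a$. Let $W$ be the odd unimodular lattice of
signature $(2,m-2)$. It has an even hyperbolic plane~$U$ as an orthogonal
summand.

Changing the signature of $W\otimes F$ to $(0,m)$ at $e-1$ real places changes
an even number of Hasse invariants. So there is a space~$T$ with the required
signatures and with $T_p=W\otimes F\otimes\QQ_p$ for all~$p$. The lattices
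$W\otimes\mathfrak a\otimes\ZZ_p$ define a unimodular lattice in~$T$. Let $M$ be
its sum with~$\la1\ra$.

We lift $\Gal(F/\QQ)$ by its action on~$\mathfrak a$, and $c$ by exchanging the
two coordinates of~$U$. At~$2$ the former lifts preserve $\Lambda_+$ because
they have odd order. The latter does so because it is supported on an even
unimodular summand, and hence acts trivially on $M_0^\vee/M_0$. So $(*)$ holds
with $N=\la1\ra$ and $\rho=1$.

\head{Step 8: the count}
The conjugacy class of $K.\Delta$ is given by~$K$ and the conjugacy class
of~$\Delta$ in~$B_e$. Let $\Delta$ be admissible. If $c\in\Delta$, this class is
determined by the isomorphism class of the pair $(\Delta,c)$, and $|\Delta|=2d$
with $d\mid e$. If $c\notin\Delta$, it is determined by the isomorphism class
of~$\Delta$, and $|\Delta|=d$ with $d\mid e$. For $d=1,\dots,10$ the numbers of
such pairs and of such groups are
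\[
 1,2,1,6,1,4,1,21,2,4\qquad\text{and}\qquad1,1,1,2,1,2,1,5,2,2 .
\]
We sum over $d\mid e$. For $e=8$ we discard the two classes with
$\la\Delta,c\ra\cong C_2^4$.
\[
\begin{array}{l|cccccccccc}
 e&1&2&3&4&5&6&7&8&9&10\\ \hline
 \text{classes of }\Delta&2&5&4&13&4&13&4&37&8&13\\
 \text{values of $m$ in (i)}&19&8&5&3&2&1&1&0&0&0\\
 \text{values of $m$ in (ii)}&10&5&3&2&2&1&1&1&1&1
\end{array}
\]
The totals are $162$ and~$166$, and the proof is complete.
\hfill\qed

\begin{remark-non}
The Sato--Tate group of all of $\HH^2(X)(1)$ is a subgroup of the product of
$\ST(X)$ and the finite Galois image on $\NS(X_{\bar k})$, and it surjects onto
both factors. We do not enumerate these larger groups. Nor do we decide which of
the $328$ groups occur over a given number field.
\end{remark-non}

\section{Component groups of K3 surfaces}

The theorem determines the finite groups that occur as $\pi_0\ST(X)$. They are
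the $18$ groups of order at most~$10$, together with the $24$ groups of order
between $12$ and~$20$ that have a central involution and are not~$C_2^4$. In
particular $\ST(X)$ has at most $20$ components, and at most $14$ if the
endomorphism field is totally real. Both bounds are attained. The least common
multiple of the possible numbers of components is~$5040$. By comparison, the
normaliser of the identity component has $2^e\,e!$ components.

In the CM case, formula~\eqref{eq:st} recovers the description of the component
group by Elsenhans and Jahnel~\cite{EJ2}. In the real case it shows that the
component group is an extension of the Galois image in $\Aut(E)$ by a group of
order at most~$2$. The theorem shows that this extension need not split. For
instance, $Q_8$ occurs with identity component $\SO(5)^4$ on a surface of
geometric Picard number~$2$.

Complex K3 surfaces with a prescribed endomorphism field were constructed by
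van Geemen~\cite{vG}, Taelman~\cite{Tae}, and Bayer-Fluckiger, van Geemen and
Sch\"utt~\cite{BGS}. In particular, every CM field of degree at most~$20$
occurs~\cite{Tae}. Step~1 restricts the fields over which such a surface can be
defined. The Galois action on~$E$ is compatible with~$\sigma$, so
$\Delta\cong\Gal(k\cdot\sigma E/k)$ in the CM case. Consequently, if $E$ is a
multiquadratic CM field of degree~$16$, then every field of definition of the
surface contains a quadratic subfield of~$\sigma E$. No K3 surface over~$\QQ$
has such an endomorphism field.

\end{document}
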